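# Markovian riffle shuffles: optimal mixing order, and cutoff for neat shuffles

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the Markovian riffle shuffle of Aldous and Diaconis, successive cards fall from different hands with probability $p$. We prove that for every fixed $p\in(0,1)$ the mixing time has order $\log n$. The best previous bound for $p\ne1/2$ was $O(\log^4n)$. For all $p$ close enough to $1$ we prove total variation cutoff at time $\log n/h(p)$, where $h$ is the binary entropy. A sufficiently neat dealer therefore mixes the deck as soon as the information-theoretic bound allows.

## 1. Introduction

Fix $p\in(0,1)$ and put $q=1-p$. Let $\xi(1),\dots,\xi(n)$ be a binary word whose first letter is fair, and in which each later letter independently differs from its predecessor with probability $p$. Cut off as many cards as there are zeros, and interleave the two packets as the word dictates.

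The case $p=1/2$ is the Gilbert–Shannon–Reeds shuffle. Smaller $p$ gives *clumpy* shuffles, and larger $p$ gives *neat*, or *dealer*, shuffles. The model is described by Aldous [1] and Diaconis [7]. The first open problem of Conger and Viswanath [6] is to determine how its mixing time depends on $p$.

**Previous results.** For $p=1/2$, Bayer and Diaconis [3] proved cutoff at $\frac32\log_2n$. Sellke [17] and Sellke, Shi and Wang [18] proved cutoff for general cuts followed by a *uniform* interleaving. The latter paper calls non-uniform interleavings the main remaining challenge, and notes that cutoff is not known for any version of them.

For fixed $p\neq1/2$, the best upper bound has been $O(\log^4n)$, due to Jonasson and Morris [12]; see [11] for a recent account. For the related Thorp shuffle on $2^d$ cards, the order $\log n$ was recently obtained by OpenAI, as reported in [14]. We do not use that result.

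**New results.** Let $\mu_t$ be the law of the deck after $t$ shuffles and $\nu$ the uniform law on $S_n$. Put
$$d_n(t)=\|\mu_t-\nu\|_{TV},\qquad h=-p\log p-q\log q .$$
Logarithms are natural, and $H$ denotes Shannon entropy.

**Theorem 1.**

(a) For every $p\in(0,1)$, the mixing time is $\Theta_p(\log n)$.

(b) There is $p_0<1$ such that for every fixed $p\in(p_0,1)$,
$$\lim_{n\to\infty}d_n(\lceil c\log n\rceil)=\begin{cases}1,&c<1/h,\\0,&c>1/h.\end{cases}$$

(c) For every $p\in(0,1)$ and $c>0$,
$$H(\mu_{\lceil c\log n\rceil})=(\min(ch,1)+o(1))\,n\log n .$$

To our knowledge, (b) is the first cutoff theorem for a fixed riffle shuffle with non-uniform interleaving. The formula in (b) cannot hold for all $p$, since it fails at $p=1/2$. We do not compute $p_0$, and cutoff for the remaining $p\ne1/2$ is left open.

The upper bounds come from one statement.

**Theorem 2.** There are constants $K(p)<\infty$, with $K(p)\le C\log(1/q)$ for $p\ge1/2$ and $C$ absolute, such that $d_n(\lceil c\log n\rceil)\to0$ whenever $c>\max(1/h,K(p))$.

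**Outline.** Section 3 shows that functions of $n/\mathrm{polylog}\,n$ cards equilibrate in time $K(p)\log n$. Section 4 shows that just after time $\log n/h$, the entropy deficit of the whole deck is $o(n\log n)$, even when some intermediate positions are revealed. Section 5 improves the deficit to $n/\log^Cn$ for every $C$, and Section 6 deduces convergence in total variation. These last two steps use no additional shuffles, which is what preserves the sharp constant. They make progress by revealing fewer intermediate positions.

## 2. Preliminaries

Throughout, $n$ is large and $L=\lfloor\log_2n\rfloor$. Constants may depend on $p$ and $c$ unless called absolute. A quantity is *negligible* if it is $O(\log^{-C}n)$ for every $C$. We write $J$ for the doubly stochastic matrix with equal entries, and $\|\cdot\|_{HS}$ for the Hilbert–Schmidt norm. Closeness of laws refers to total variation.

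### 2.1 Inverse shuffles

We work with inverse shuffles, which changes neither $d_n(t)$ nor $H(\mu_t)$. A *step* gives the card in position $z$ the letter $\xi(z)$ and moves the zeros to the top, preserving order within each letter. Let $Z(z)$ count the zeros among the first $z$ letters. The card moves to $Z(z)$ if $\xi(z)=0$, and to $Z(n)+z-Z(z)$ otherwise.

Call a word *regular* if $|Z(z)-z/2|\le\sqrt n\log n$ for all $z$. This fails with probability $n^{-\omega(1)}$. Under a regular word,
$$z\mapsto \tfrac12(z+n\xi(z))+O(\sqrt n\log n).\tag{1}$$
We use the following *separation facts*.

- Two cards that get the same letter do not move farther apart.
- Under regular words, two positions at distance $o(n)$ that get different letters land at distance $(1/2+o(1))n$.
- Two positions at cyclic distance at least $n^{3/4}$ stay at distance at least $\sqrt n$ for $L/5$ regular steps.

The last two follow from (1), and hold even if the two positions are moved by different regular words.

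### 2.2 Cells

Fix an even $\ell$. Using an independent uniform offset, cut a word into blocks of $2\ell+1$ letters, ignoring incomplete blocks. A *wall* is a bond between two equal adjacent letters. Bond $j$ of a block joins its sites $j$ and $j+1$.

Suppose a block has exactly one wall, at bond $j$ or $j+\ell$, where $1\le j\le\ell$. Call sites $j+1,\dots,j+\ell$ a *cell*. Its letters alternate. Complementing them moves the wall between bonds $j$ and $j+\ell$, so it preserves the probability of the word. It exchanges the destinations of the first two sites of the cell, of the next two, and so on. No other destination changes.

The *environment* is the offset together with the word modulo these complementations. Given the environment, each cell has an independent fair *coin*. A cell with $\ell=2$ is called a *switch*. Local exchanges of this kind are also the starting point of [12].

A *window* is a run of at most $L/5$ steps in which cells are marked. Its environment is *regular* if all compatible words are regular. Coins change $Z(z)$ by at most $1$, so this has probability $1-n^{-\omega(1)}$. Put
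$$\kappa=\frac{2\ell^2qp^{2\ell-1}}{2\ell+1}.$$

**Lemma 3.** Consider a window of $w$ steps.

(i) A uniformly placed card visits at least $\kappa w/2$ cells, except with probability $e^{-\kappa w/8}+O(w/n)$.

(ii) In a regular environment, two cards share at most $\ell-1$ cells.

(iii) In a regular environment, fix some coins and leave the rest fair. The one-card transition matrix $B$ satisfies $\sum_xB(y,x)^2=\mathbb E\,2^{-N}$, where $N$ counts the fair coins met by a card started at $y$.

*Proof.* (i) A position more than $2\ell+1$ from the ends lies in a cell with probability $\kappa$, independently of the past. The card's position is always uniform. Apply Chernoff's bound.

(ii) After the first shared cell the distance is below $\ell$. While the letters agree it never increases, and it halves at every shared cell. Once the letters differ, the cards stay apart for the rest of the window.

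(iii) Two possible paths from $y$ that diverge get different letters, so they do not meet again. A path through $N$ fair coins has probability $2^{-N}$. ∎

### 2.3 Two tools

A function on $S_n$ has *degree at most $k$* if it is a linear combination of functions that each depend on at most $k$ values of the permutation. By Young's rule, this means that its Fourier transform is supported on partitions with $\lambda_1\ge n-k$.

The next lemma is a known Brascamp–Lieb inequality [5, 2].

**Lemma 4.** Let $X_1,\dots,X_j$ be disjoint subsets of $[n]$. Let $Q_i$ and $\nu_i$ be the laws of $g|_{X_i}$ under a law $Q$ on $S_n$ and under $\nu$. Then
$$\sum_i\mathrm{KL}(Q_i\|\nu_i)\le2\,\mathrm{KL}(Q\|\nu).$$
Consequently $\mathbb E_\nu\prod_i\phi_i(g|_{X_i})\le\prod_i(\mathbb E_\nu\phi_i^2)^{1/2}$ for positive functions $\phi_i$.

*Proof.* Run continuous-time random transpositions $g\mapsto(x\,y)g$ from $Q$. The function $(a-b)\log(a/b)$ is jointly convex. Hence the entropy dissipation of the $i$th restriction is at most the part of the total dissipation due to moves that change that restriction. Each move changes at most two restrictions. Sum over $i$ and integrate over time.

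For the second claim, take $Q$ proportional to $\prod\phi_i$ and apply the variational formula for entropy to each $Q_i$. ∎

## 3. Few cards

In this section $\ell=2\lceil1/q\rceil$. For $p\ge1/2$, the number $\kappa$ is then bounded below by an absolute constant. Call a time *short* if it is at most $K(p)\log n$ for some function $K$ of the kind in Theorem 2. Put
$$n_0=\lfloor n/\log^{8\ell}n\rfloor,\qquad m_*=\lfloor2n/\sqrt{\log\log n}\rfloor .$$

**Lemma 5.** After a short time, the positions of any two cards are within $n^{-200}$ of uniform.

*Proof.* By submultiplicativity, it suffices to couple the pair with a stationary pair in a short time, with failure probability $O(n^{-1/10}\log n)$.

First run the pairs independently until our two cards are at cyclic distance at least $n^{3/4}$. Letters at distance $g$ differ with probability $(1-(1-2p)^g)/2$. Cards near opposite ends of the deck separate if their letters agree, which has probability $1/2-o(1)$. Nearby cards separate if their letters differ.

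For $p\le1/2$, the letters differ with probability at least $p$. For $p>1/2$, they differ with probability at least an absolute constant if $g$ is odd or $g\ge1/q$. If $g<1/q$ is even, then with probability $p^g$ there is no wall between the cards and $g$ halves. With probability at least $p^{2/q}\ge1/16$, this continues until $g$ is odd. So this stage ends within a short time, except with probability $1/n$.

For the next $\lfloor L/5\rfloor$ steps, the cards of each pair are at least $\sqrt n$ apart, except with probability $O(n^{-1/4})$. We can therefore give both pairs the same letters, with exponentially small error. By (1), corresponding cards are then within $O(n^{4/5})$ of each other.

During the following $L$ steps, the stationary pair divides the deck into three gaps of length at least $n^{9/10}$, except with probability $O(n^{-1/10}\log n)$. Again match the letters. Given these letters, the numbers of zeros in the three gaps are independent.

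By the local limit theorem for a two-state chain, the count in a gap of length $g$ is within $O(g^{-1/4})$ of a rounded normal variable with mean $g/2$ and variance $gq/(4p)$. (Fourier inversion of the $2\times2$ transfer matrix gives pointwise error $O(1/g)$, uniformly in the boundary letters.) Corresponding gaps have ratio $1+O(n^{-1/10})$. So, with failure probability $O(n^{-1/10})$, we can make corresponding counts differ by any prescribed integers within $O(1)$ of half the differences of the gaps.

Choose these integers so that $Z(n)$ agrees and each card's displacement is halved and rounded toward zero. After $L$ steps the pairs coincide. ∎

A *round* consists of $k$ windows of $w=\lfloor L/5\rfloor$ steps, separated by independent runs of steps called *spacers*. Here $k=\lceil C/\kappa\rceil$ with $C$ a large absolute constant. A spacer is *$(r,a)$-uniform* if its law is within $n^{-a}$ of a law that gives each assignment of $r$ values at most $1+n^{-a}$ times its uniform probability.

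**Lemma 6.** Mark $m\le m_*$ uniformly placed cards. Suppose the spacers of a round are $(r,a)$-uniform, where $1\le a\le100$, and where $r=2$ if $m=0$ and $r=\lceil\log^2n\rceil$ otherwise. Let $M$ be the transition matrix of an unmarked card, given the spacers, the environments and the marked trajectories. Then
$$\mathbb E\|M-J\|_{HS}^2=O(n^{1-a}).$$

*Proof.* The conditioning fixes exactly the coins of cells visited by marked cards. The matrix $M$ is doubly stochastic of size $n-m$.

Let $B$ be the corresponding matrix for one window. An unmarked card has at most $\ell w$ cell-mates, and shares fewer than $\ell$ cells with each. The probability that at least $\kappa w/4$ of its cells contain a marked card is thus at most
$$2^{\ell w}(2m/n)^{\kappa w/(4\ell)}=n^{-\omega(1)}.$$
Lemma 3 gives $\mathbb E\|B\|^2_{HS}\le n^{1-c_1\kappa}$ with $c_1>0$ absolute.

Suppose first that the spacers are uniform permutations. Then the window matrices $B_j$ are independent, and are joined by independent uniform bijections of the unmarked positions. Schur orthogonality gives
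$$\mathbb E\|M-J\|_{HS}^2=(n-m-1)^{1-k}\prod_j\mathbb E\|B_j-J\|_{HS}^2\le n^{-100}.$$

In general, fix the window words, their offsets and the marked starting positions. The quantity $\|M\|_{HS}^2=1+\|M-J\|_{HS}^2$ is at most $n$. It is a sum, over pairs of paths with common endpoints, of the products of their conditional probabilities.

Each term is nonnegative and is determined by $O(\log n)$ adaptive queries to the spacers and their inverses. Indeed, we check the two paths, and trace back to the start every card in a cell they visit. For $m=0$, two queries per spacer suffice. Summing over the possible answers shows that $\mathbb E\|M\|_{HS}^2$ is at most $(1+n^{-a})^k$ times its value for uniform spacers, plus $kn^{1-a}$. ∎

**Proposition 7.** There is a short time $t_1$ such that, for all $t\ge t_1$, the law $\mu_t$ is within $n^{-50}$ of a law $\mu'$ satisfying
$$|\mathbb E_{\mu'}g-\mathbb E_\nu g|\le n^{-50}\,\mathbb E_\nu|g|\qquad\text{for all }g\text{ of degree at most }n_0 .$$

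*Proof.* Take four consecutive rounds, numbered $0$ to $3$, with spacers from Lemma 5. Call the spacers and environments *good* if the environments are regular and each round's one-card matrix has entries at most $(1+n^{-2})/n$. By Lemma 6 with $m=0$, this fails with probability $O(n^{-93})$. Fix good spacers and environments.

Two cards are *mates* in a round if they share a cell during it. A card has at most $D=O(\log n)$ mates in a round.

**Step 1: expansion.** Let $n_1=n/\log^{6\ell}n$, and let $b$ be a large constant. Let $G$ be the following event:

> In every set $X$ of at most $n_1$ cards, at least half the cards have at most $b$ mates in $X$ in round 1 or in round 3.

We show that $\mathbb P(G^c)\le n^{-90}$. If $X$ violates the condition, then $N>|X|/2$ of its cards have more than $b$ mates in $X$ in both rounds. Let $Y$ and $Y'$ be their sets of positions at the beginning and end of round 2.

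Sample $X$ at rate $(\log b)/b$, and add those of the $N$ cards that have no sampled mate in round 1. The expected size of the result is at most $2N(1+\log b)/b\le N/(4\ell)$. So some set of at most this size contains each of the $N$ cards or one of its mates. Given round 1, the number of possibilities for $Y$ is therefore at most
$$(n/N)^{N/(4\ell)}(C\log n)^N.$$
The same bound holds for $Y'$ given round 3.

Fix $Y$ and $Y'$. Let $u_t(z)$ be the probability that a single card, at $z$ at time $t$ of round 2, ends the round in $Y'$. Apply Hölder's inequality within each cell, as in [8]. It shows that the product of $u_t^{1/\ell}$ over the cards started in $Y$ is a supermartingale. So round 2 maps $Y$ onto $Y'$ with probability at most $(2N/n)^{N/\ell}$. For large $b$, this gives
$$\mathbb P(G^c)\le\sum_{b/2<N\le n_1}\big((N/n)^{1/(2\ell)}C\log^2n\big)^N\le n^{-90}.$$

**Step 2: the kernel of $m\le n_1$ cards.** Let $P(y,x)$ be the probability that $G$ holds and the four rounds send the $m$-tuple $y$ to $x$. Write $P=\sum_rP_r$, where $r$ is the size of the set $X$ of those cards that have a mate among the $m$ cards in round 0.

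On $G$, we can split $X$ into successive layers, each containing at least half of what remains. Each card then has a designated round in which it has at most $b$ mates in its own and later layers. There are at most $8^r$ choices of layers and designations. Designate round 0 for the cards outside $X$.

Fix these choices. Reveal the trajectories one at a time, from the last layer to the first, and then those outside $X$. In its designated round, a card of $X$ must share at most $b\ell k$ cells with cards already revealed. A card outside $X$ must share none.

Each shared cell multiplies the conditional probability of a path by at most $2$. After the designated round, the conditional evolution is doubly stochastic, so it does not increase maximal probabilities. Therefore
$$P_r(y,x)\le2\binom mrC^rn^{-m}.$$

Now let $y$ be uniform, and condition on round 0. Suppose each of $r$ specified cards has a mate among them. Then, in a fixed order or in its reverse, at least half have an earlier mate. Hence
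$$\sum_{y,x}P_r(y,x)\le n^m\binom mr2^{r+1}(2mD/n)^{r/2}.$$
Multiply these two bounds, take square roots and sum over $r$:
$$\|P\|_{HS}\le2\big(1+C(mD/n)^{1/4}\big)^m\le2\exp\big(m(m/n)^{1/5}\big).\tag{2}$$

**Step 3: Fourier coefficients.** Let $\tilde\mu$ be the law of the four rounds conditioned on goodness and on $G$. By convexity, its $m$-card kernel satisfies (2) with the factor $2$ replaced by $3$. We now use multiplicities in the action on tuples, as is also done in [10].

Let $1\le l\le n_0$ and $m=\lfloor l(n/l)^{1/6}\rfloor$. Then $m\le n_1$ and $m(m/n)^{1/5}\le l$. By the branching rule, $\lambda=(n-l,\bar\lambda)$ has multiplicity $\binom mld_{\bar\lambda}$ in the action on $m$-tuples. Its dimension satisfies $d_\lambda\le\binom nld_{\bar\lambda}$. Thus
$$\sum_{\lambda_1=n-l}d_{\bar\lambda}\|\widehat{\tilde\mu}(\lambda)\|_{HS}^2\le9e^{2l}\binom ml^{-1}\le(l/n)^{l/7}.$$

Take $\mu'=\tilde\mu^{*1000}$. By Fourier inversion, the projection of its density onto degree at most $n_0$ differs from $1$, at every point, by at most
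$$\sum_{l=1}^{n_0}\sum_{\lambda_1=n-l}d_\lambda\|\widehat{\tilde\mu}(\lambda)\|_{HS}^{1000}\le\sum_{l=1}^{n_0}\binom nl(l/n)^{500l/7}\le n^{-50}.$$
This proves the claim for $t_1$ equal to $4000$ rounds, which is a short time. Further convolution preserves it. ∎

**Corollary 8.** There is a short time $t_2\ge t_1$ with the following property. For $t\ge t_2$ and $m\le m_*$, the relative entropy from uniform of the positions of $m$ cards after $t$ steps, averaged over their starting positions, is at most $n^{-40}$.

*Proof.* Use one round with spacers of length $t_1$. These are $(\lceil\log^2n\rceil,50)$-uniform. Apply the chain rule one card at a time, in the manner of [9]. By convexity and $\mathrm{KL}\le\chi^2$, each term is at most $\mathbb E\|M-J\|^2_{HS}=O(n^{-49})$. Further steps do not increase relative entropy. ∎

## 4. The entropy deficit is $o(n\log n)$

We begin the proof of Theorem 2. Fix $c>1/h$ such that
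$$T=\lceil c\log n\rceil\ge\max(4t_2,20L).$$
Since $t_2$ is short, it suffices to prove $d_n(T)\to0$ under these assumptions.

Put $\varepsilon=\min(ch-1,1/10)/3$ and $w=\lfloor\varepsilon\log n\rfloor$. Divide the $T$ steps into consecutive intervals
$$I_0,\ W_1,\ I_1,\ W_2,\ I_2 .$$
The $W_j$ are windows of $w$ steps, now with $\ell=2$. The *phases* $I_j$ each have length at least $T/4$.

Let $z_t(i)$ be the position of card $i$ after step $t$. Take $z_0$ uniformly random and independent of the words. Then $\pi=z_T\circ z_0^{-1}$ has law $\mu_T$. Write $\mathbb P$ for the true law. Write $\mathbb P^*$ for the *ideal* law, in which each phase is replaced by an independent uniform permutation.

Call cards $1,\dots,m_*$ *pinned*. Let $\mathcal F_0$ consist of $z_0$ and the words and offsets of both windows. Let $O$ consist of $z_T$ and the positions of the pinned cards at the ends of $I_0$ and $I_1$. Under $\mathbb P^*$, given $\mathcal F_0$, the variable $O$ is uniform on at most $n^{n+2m_*}$ values. Let $f$ be the density of $\mathbb P$ with respect to $\mathbb P^*$ on $(\mathcal F_0,O)$. Note that $\log f\le3n\log n$.

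**Proposition 9.** Let $\gamma=(\log\log n)^{-9}$ and $A_0=C_0\gamma n\log n$, with $C_0$ a large constant. Then $\mathbb P(\log f>A_0)$ is negligible.

The idea is as follows. A card's position reveals its last $L$ letters. If its neighbors at those steps are uncertain, each letter carries entropy $\log2$. If they are not, we can cheaply locate the card earlier and continue backward. A card traced all the way back carries entropy $hT>\log n$.

*Proof.* **Step 1: typical cards.** Choose an integer $R\ge1$ with $R=O(\log(1/\gamma))$ and $|1-2p|^R\le\gamma$. The *neighbors* of a card at step $t$ are the other cards within distance $R$ just before that step. Put $u=\log^{1/10}n$. Call a card *typical* if

- no card is its neighbor at more than $u$ steps, and
- it has a pinned neighbor at no more than $\varepsilon\log n$ steps.

Two neighbors get different letters with probability at least $\min(p,q)$ at each step. They then stay apart for $L/5$ steps. So each pair has $O(1)$ spells as neighbors, and the length of a spell has an exponential tail. A union bound over starting steps and offsets shows that the first condition fails with negligible probability.

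Given the words and the card's own start, the pinned cards are uniformly placed, and $Rm_*/n\to0$. Chernoff's bound, with weights at most $u$, shows that the second condition also fails with negligible probability. Hence at most $\gamma n$ cards are atypical, outside an event of negligible probability.

Let $G$ be the event that this holds and $\log f>A_0$. Suppose $\mathbb P(G)\ge1/n$, and put $\mathbb Q=\mathbb P(\cdot\mid G)$. Counting the values of $O$ with $f>e^{A_0}$ gives
$$H_{\mathbb Q}(O\mid\mathcal F_0)\le(n+2m_*)\log n-A_0.\tag{3}$$
We will contradict (3). In the rest of the proof, expectations and entropies refer to $\mathbb Q$.

**Step 2: side information.** An unpinned card has one *track*, the interval of steps $(0,T]$. A pinned card has three tracks, one for each phase. There are $n+2m_*$ tracks.

We construct side information $Y$, and write $\mathcal G=\sigma(\mathcal F_0,O,Y)$. Each track $(t^-,t^+]$ will have a $\mathcal G$-measurable *anchor* $a\in(t^-,t^+]$. Its steps in $(\max(t^-,a-L),a]$ are *fresh*, and those in $(a,t^+]$ are *frozen*. We require that $\mathcal G$ determine the card's letters at all fresh and frozen steps.

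At any time the deck is sorted by the cards' last $L$ letters, most recent first (or by all their letters, before time $L$). The multiset of these strings has at most $4^n$ possible values. Given the multiset, a card's position determines its string. So we may start with $a=t^+$, letting $Y$ contain the multisets at the ends of the three phases.

A label is *heavy* for a card, a step and an offset in $\{\pm1,\dots,\pm R\}$ if, given $\mathcal G$, it is the neighbor at that offset with probability at least $1/\log n$. A fresh step is *suspicious* if some actual neighbor is heavy for its offset.

*Claim.* We can arrange that the expected number of suspicious steps is at most $9\gamma nT$, while
$$H(Y\mid\mathcal F_0,O)\le n\log^{0.8}n,\qquad H(\mathbf a)=O(n/\gamma^2),\tag{4}$$
where $\mathbf a$ is the vector of anchors.

To prove this, split time into epochs of $v=\lceil\sqrt{\log n}\rceil$ steps. Suppose the expected number exceeds $9\gamma nT$. Discard the suspicious steps of atypical cards and those later than $a-\gamma T$. Also discard those in an epoch where their track has fewer than $\gamma v$ suspicious steps. At most $8\gamma nT$ are discarded. So in some deterministic epoch, at least $\gamma n/2$ tracks in expectation have a remaining suspicious step. Select these tracks, and add the following to $Y$:

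1. the set of selected tracks;
2. the words in the epoch, and the multiset of strings at its end;
3. for each card, step of the epoch and offset, whether the neighbor is heavy, and if so which of the at most $\log n$ heavy labels it has;
4. in the graph on cards formed by these heavy neighbors, the position at the end of the epoch of one card from each component of size at least $\gamma v/u$.

The card of a selected track is typical, so it lies in such a component. The words of the epoch and the revealed offsets propagate the one known position through the component. We may therefore move the selected anchors to the end of the epoch. The added entropy is
$$O\big(nvR\log\log n+nu\log n/(\gamma v)\big)=O(n\log^{0.7}n).$$

The expected sum of the anchors drops by at least $\gamma^2nT/4$. So the procedure, repeated with the enlarged $\mathcal G$, stops after $O(\gamma^{-2})$ rounds. The anchors are determined by the selected sets. This proves the claim.

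**Step 3: a list of letters.** Let $\mathcal E$ be an independent random set that contains each card independently with probability $\gamma$. List, in time order, the letters of cards outside $\mathcal E$ at their fresh and frozen steps within the phases. At each step, list first the frozen pinned cards, then the frozen unpinned cards, and then the fresh cards by label. Then
$$H(O,Y\mid\mathcal F_0)\ge H(\text{list}\mid\mathcal F_0,\mathbf a,\mathcal E).\tag{5}$$

Let $\mathcal F_{t-1}$ consist of $\mathcal F_0$ and the words before step $t$. Given $\mathcal F_{t-1}$, we may order each of the two frozen groups by position. The *nominal law* of a listed letter is its conditional law in an ordinary Markov word, given the letters at the positions listed earlier in that step.

Let $\delta_{i,t}$ be the relative entropy from the nominal law of the letter's $\mathbb Q$-law given $\mathcal F_{t-1},\mathbf a,\mathcal E$ and those earlier letters. Set $\delta_{i,t}=0$ for unlisted letters. The chain rule gives
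$$\mathbb E\sum\delta_{i,t}\le\mathrm{KL}(\mathbb Q\|\mathbb P)+H(\mathbf a)=O(n/\gamma^2).$$
By Cauchy–Schwarz,
$$\mathbb E\sum\sqrt{\delta_{i,t}}=O(n\sqrt{\log n}/\gamma).\tag{6}$$

*Frozen letters.* Conditioning also on $\mathcal F_{t-1}$ only lowers their joint entropy. Consider a frozen card with no pinned neighbor.

If it is pinned, all earlier listed positions are more than $R$ away, and its nominal entropy is at least $\log2-O(\gamma)$. If it is unpinned, all earlier listed positions within distance $R$ lie on one side, and its nominal entropy is at least $h-O(\gamma)$. Nominal probabilities are bounded away from $0$ and $1$, so passing to the $\mathbb Q$-law costs $O(\sqrt{\delta_{i,t}})$.

*Fresh letters.* Here we do not condition on $\mathcal F_{t-1}$. The argument is a nonlinear form of the random erasure argument of Katz and Trevisan [13].

Let $\chi=\pm1$ encode the letter of card $i$ at step $t$. When this letter is fresh and listed, let $\theta$ be the mean of $\chi$ given $\mathcal F_0,\mathbf a,\mathcal E$ and the earlier entries, indexed by card and step. Otherwise put $\theta=0$. The letter's conditional entropy is at least $\log2-|\theta|$. With $\phi=\operatorname{sign}\theta$, we have $\mathbb E|\theta|=\mathbb E[\phi\chi]$, and $\phi\chi$ is determined by $(\mathcal G,\mathcal E)$.

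Let $N$ be the set of neighbors of $i$, and put $W=\gamma^{-|N|}1_{\{N\subseteq\mathcal E\}}$. When $W>0$, the nominal law is within $O(\gamma)$ of fair. Hence
$$|\mathbb E[\phi\chi W]|\le O(\gamma)+\gamma^{-2R}\,\mathbb E\sqrt{2\delta_{i,t}} .$$

Let $S$ be the event that some neighbor is heavy. Take two copies of the process, conditionally independent given $\mathcal G$. The probability that neither has a heavy neighbor but their neighbor sets intersect is at most $4R^2/\log n$. For disjoint sets, the corresponding variables $W-1$ are uncorrelated as functions of $\mathcal E$. Therefore
$$\mathbb E\Big(\mathbb E[(W-1)1_{S^c}\mid\mathcal G,\mathcal E]\Big)^2\le4R^2\gamma^{-2R}/\log n .$$
It follows that
$$|\mathbb E[\phi\chi(W-1)]|\le2R\gamma^{-R}/\sqrt{\log n}+2\,\mathbb Q(\text{the step is suspicious}).$$
Now $\gamma^{-2R}=(\log n)^{o(1)}$. So the claim and (6) give $\sum_{i,t}\mathbb E|\theta|=O(\gamma n\log n)$.

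**Step 4: adding up.** Give each track a score, counting only steps within the phases. A fresh step scores $\log2$. A frozen step without a pinned neighbor scores $\log2$ if the card is pinned, and $h$ otherwise. By Step 3, the right side of (5) is at least the expected total score minus $O(\gamma n\log n)$.

Every track of a typical card scores at least $L\log2\ge\log n-1$. This is immediate if $(a-L,a]$ lies within a phase. There are three other cases.

- The card is pinned. Then the whole phase is fresh or frozen, and the score is at least $(T/4-\varepsilon\log n)\log2$.
- The card is unpinned and $a<L$. Then the score is at least $h(T-3\varepsilon\log n)\ge\log n$.
- The card is unpinned and $(a-L,a]$ meets a window. Then $T-a\ge T/5$, and the score is at least $(L-2w)\log2+h(T/5-3\varepsilon\log n)\ge L\log2$.

Together with (4), this gives
$$H(O\mid\mathcal F_0)\ge(n+2m_*)\log n-O(\gamma n\log n),$$
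with a constant independent of $C_0$. For large $C_0$ this contradicts (3). Hence $\mathbb P(G)<1/n$. ∎

**Remark 10.** With no pinned cards and no windows, the same proof uses only $c>1/h$. Thus $\mathrm{KL}(\mu_{\lceil c\log n\rceil}\|\nu)=o(n\log n)$ for every $p$ and every $c>1/h$.

## 5. The deficit is negligible compared with $n$

For a random variable $X$, write $\mathrm{KL}(X)$ for the relative entropy of its $\mathbb P$-law from its $\mathbb P^*$-law. For $m\le m_*$, let $O_m$ consist of:

- $z_0$ and $z_T$;
- the environments of both windows;
- the positions of cards $1,\dots,m$ throughout both windows, including their beginnings and ends.

This is a function of $(\mathcal F_0,O)$. Put $D_m=\mathrm{KL}(O_m)$.

**Proposition 11.** For $m_0=\lceil n/\log n\rceil$, the ratio $D_{m_0}/n$ is negligible.

*Proof.* Put $\eta=(\log\log n)^{-2}$ and $s=\lceil\eta n\rceil$. We show that, uniformly for $m+s\le m_*$,
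$$D_m\le\tfrac23D_{m+s}+n\cdot\text{negligible}.\tag{7}$$
Since $D_m\le3n\log n$, iterating $\lfloor(\log\log n)^{3/2}\rfloor$ times proves the proposition.

**Step 1: the network of $s$ cards.** Let $F=\{m+1,\dots,m+s\}$. Write $O_m=(U_0,\rho)$, where $\rho=z_T|_F$ and $U_0$ is the rest. The range of $\rho$ is determined by $U_0$. Let $U$ be $U_0$ together with the *sets* of positions occupied by $F$ throughout the windows.

Given $U$, the motion of $F$ in window $j$ is a bijection $\beta_j$ between two known $s$-sets. It is determined by the coins of the *internal* switches, those containing two cards of $F$. Thus
$$\rho=\tau_2\beta_2\tau_1\beta_1\tau_0 .$$
Here $\tau_0$ maps the labels in $F$ to their positions at the start of $W_1$. The maps $\tau_1$ and $\tau_2$ are restrictions of the permutations of $I_1$ and $I_2$. Identify each of these $s$-sets with $[s]$, and put $\tau=(\tau_0,\tau_1,\tau_2)$.

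Flipping an internal coin changes neither $U$ nor $\tau$. So under both laws, the internal coins are independent and fair given $(U,\tau)$. Under $\mathbb P^*$, the triple $\tau$ is uniform given $U$. Hence
$$D_{m+s}=\mathrm{KL}(U)+\Delta_\tau,\qquad D_m=\mathrm{KL}(U_0)+\Delta_\rho,\tag{8}$$
where $\Delta_\tau=3\log s!-H(\tau\mid U)$ and $\Delta_\rho=\log s!-H(\rho\mid U_0)$.

Let $B_j$ be the transition matrix of $\beta_j$ given $U$. Let $\Gamma=B_1\tau_1B_2$, viewing $\tau_1$ as a transition matrix. Define $\beta_j'$ and $\rho'$ by resampling the internal coins. Write
$$\|A\|_\square=\max\{|x^{\mathsf T}Ay|:x,y\in[-1,1]^s\}.$$
We claim that for some constant $c_2>0$, the negligible quantity $\zeta=n^{-c_2\eta}$ satisfies
$$\mathbb E\|\Gamma\|^2_{HS}=O(\zeta s),\quad\ \mathbb E\,\mathrm{cyc}(\rho^{-1}\rho')=O(\zeta^{1/2}s),\quad\ \mathbb E\|\Gamma-J\|_\square=O(\zeta^{1/4}s\sqrt{\log n}),\tag{9}$$
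where cyc counts cycles.

These quantities involve only the environments, the cards of $F$ and the resampled coins. By Corollary 8, it suffices to prove the bounds under $\mathbb P^*$. There $\tau_1$ is uniform and independent of both windows' networks.

By Lemma 3, a card meets distinct partners at its switches, and typically meets at least $\kappa w/2$ of them. The set $F$ is uniformly placed. Lemma 3(iii) therefore gives $\mathbb E\|B_j\|_{HS}^2\le\zeta s$, which proves the first bound.

Next, $\rho^{-1}\rho'$ is conjugate to $\tau_1^{-1}g_2\tau_1g_1$, where $g_1=\beta_1'\beta_1^{-1}$ and $g_2=\beta_2^{-1}\beta_2'$. Each $g_j$ has $\mathbb E\|B_j\|_{HS}^2$ fixed points on average. Follow the orbit of a uniform point, revealing $\tau_1$ as needed.

A query at a new point returns a uniform unused point. The next query is again new, unless that answer is fixed by $g_j$ or sent by it to a used point. So the orbit closes within $r$ steps with probability $O(r\zeta+r^2/s)$. There are at most $s/r$ longer cycles. Taking $r=\lceil\zeta^{-1/2}\rceil$ proves the second bound.

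Finally, $B_j$ has at most $\zeta^{-1/2}\|B_j\|_{HS}^2$ singular values above $\zeta^{1/4}$. So the images of the cube under $B_1^{\mathsf T}$ and $B_2$ have nets, inside the cube, of Euclidean mesh $O(\zeta^{1/4}\sqrt s)$. These nets have logarithmic size $O(\zeta^{-1/2}\|B_j\|_{HS}^2\log n)$. For fixed $x,y$ in the cube, $x^{\mathsf T}(\tau_1-J)y$ is centered and $O(\sqrt s)$-subgaussian, by Azuma's inequality. Taking the maximum over the nets proves the third bound.

**Step 2: two copies of $\rho$.** Under $\mathbb P^*$, given $U$, the permutation $\rho$ is uniform. Given also $\rho$, the law of $\rho^{-1}\rho'$ is invariant under conjugation. A permutation with $j$ cycles has a centralizer of order at most $s^j$. So $(\rho,\rho')$ has density at most $s^{\mathrm{cyc}(\rho^{-1}\rho')}$ with respect to the uniform law on pairs.

Under $\mathbb P$, the variables $\rho$ and $\rho'$ have the same law given $U$. Subadditivity and data processing give
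$$2\Delta_\rho\le2\log s!-H(\rho,\rho'\mid U)\le\Delta_\tau+\mathbb E\,\mathrm{cyc}(\rho^{-1}\rho')\log s .$$
Combining this with (8), (9) and $\mathrm{KL}(U_0)\le\mathrm{KL}(U)$ yields
$$D_m\le\tfrac12D_{m+s}+\tfrac12\mathrm{KL}(U_0)+n\cdot\text{negligible}.\tag{10}$$

**Step 3: reduction to one card.** View $\rho$ as a permutation matrix. Put $\omega=s^{-1}\mathbb E\|\mathbb E[\rho\mid U_0]-J\|_1$, using the entrywise norm. We claim that
$$\mathrm{KL}(U_0)=O\big((\omega+1/s)\,n\log n\big).\tag{11}$$

First reveal the environments and all the data of cards $1,\dots,m$. By Corollary 8, this contributes at most $3n^{-40}$. Next reveal the pairs $(z_0(j),z_T(j))$ for $j>m+s$, one at a time. Under $\mathbb P^*$, each pair is uniform on the product of the unused initial and final positions.

Let $i,i'$ be independent and uniform in $F$. Under $\mathbb P$, exchangeability shows that the next pair has the same conditional law as $(z_0(i),z_T(i))$. The pair $(z_0(i),z_T(i'))$ is within $1/s$ of uniform, even given all the words. So the next pair is within $\omega+1/s$ of uniform on average.

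On $N$ points, relative entropy from uniform is at most $1+\log N$ times total variation distance. The remaining data $z_0|_F$ contribute nothing, by exchangeability. This proves (11).

**Step 4: a quadratic bound on $\omega$.** Put $X_u=\tau_0^{-1}(u)$ and $Y_v=\tau_2(v)$. We decorrelate these variables by random conditioning, as in [15, 4].

Let $V$ be a list of independent uniform indices, whose length is uniform in $\{0,\dots,\lceil\zeta^{1/2}s\rceil-1\}$. Put $\mathcal W=(U,\tau_1,V,Y_V)$. The chain rule gives, for every $u$,
$$\sum_vI(X_u;Y_v\mid\mathcal W)\le\zeta^{-1/2}\log s .$$
Let $\alpha_u$ and $\alpha'_v$ be the laws of $X_u$ and $Y_v$ given $\mathcal W$. Since the internal coins are fair,
$$\mathbb E[\rho\mid\mathcal W]=\sum_{u,v}\Gamma(u,v)\,\mathrm{Law}(X_u,Y_v\mid\mathcal W).$$
Replace each joint law by $\alpha_u\otimes\alpha_v'$. By Pinsker's inequality, Cauchy–Schwarz and (9), this costs $O(\zeta^{1/4}s\sqrt{\log s})$ in expected $\ell^1$ norm. Also $\sum_{u,v}J(u,v)\,\alpha_u\otimes\alpha'_v=J$. It remains to bound
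$$\Big\|\sum_{u,v}(\Gamma-J)(u,v)\,\alpha_u\otimes\alpha'_v\Big\|_1.\tag{12}$$

Let $\Lambda=\zeta^{-1/8}$. Split each $\alpha_u$ and $\alpha_v'$ into its *large* entries, those above $\Lambda/s$, and its *small* entries. Let $\bar m$ and $\bar m'$ be the average total masses of the large entries in the two families.

The small parts of the $\alpha_u$ contribute at most $\Lambda\|\Gamma-J\|_\square$ to (12). To see this, test against a matrix with entries in $[-1,1]$ and bound each of its $s$ rows by $(\Lambda/s)\|\Gamma-J\|_\square$. Using columns, the same bound holds for the large parts of the $\alpha_u$ paired with the small parts of the $\alpha'_v$.

For two large parts, use $|\Gamma-J|\le(\Gamma-J)+2J$. Their contribution is at most $\|\Gamma-J\|_\square+2s\bar m\bar m'$. By (9),
$$\omega\le2\,\mathbb E[\bar m\bar m']+\text{negligible}.$$

Let $\mathcal D$ be the relative entropy of the $\mathbb P$-law of $(\tau_0,\tau_2)$ given $\mathcal W$ from its $\mathbb P^*$-law given $\mathcal W$. Then $\mathbb E\mathcal D\le D_{m+s}$. The mass of the large entries of a law is at most its relative entropy from uniform divided by $\log\Lambda-1$. So Lemma 4 gives
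$$\bar m,\ \bar m'\le\min\Big(1,\ \frac{C(\mathcal D+\zeta^{1/2}s\log s)}{\eta^2n\log n}\Big).$$

Let $f_{\mathcal W}$ be the density of $\mathbb P$ with respect to $\mathbb P^*$ on $\mathcal W$. By data processing,
$$\mathcal D\le\mathbb E[\log f\mid\mathcal W]-\log f_{\mathcal W}.$$
Since $\mathbb E(-\log f_{\mathcal W})^+\le1$, Proposition 9 shows that $\mathbb E(\mathcal D-A_0)^+/n$ is negligible. Therefore
$$\omega\le\frac{CA_0D_{m+s}}{(\eta^2n\log n)^2}+\text{negligible}.$$

By (11), $\mathrm{KL}(U_0)\le C\gamma\eta^{-4}D_{m+s}+n\cdot\text{negligible}$. Since $\gamma\eta^{-4}\to0$, inequality (10) gives (7). ∎

## 6. From entropy to total variation

We use Roichman's character bound [16]. There are absolute constants $b_0>0$ and $q_0<1$ such that, for $n>4$, every partition $\lambda$ of $n$ and every $g\in S_n$,
$$\frac{|\chi_\lambda(g)|}{d_\lambda}\le\max\Big(\frac{\lambda_1}n,\frac{\lambda_1'}n,q_0\Big)^{b_0|\operatorname{supp}g|}.\tag{13}$$
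Here $\lambda'_1$ is the number of rows of $\lambda$.

Let $r_0=\lfloor n_0/10\rfloor$. In the first step of $W_1$, choose a uniformly random ordered list of $r_0$ distinct switches whose cards both lie in $\{1,\dots,m_0\}$. Let $e_1,\dots,e_{r_0}$ be the pairs of *initial positions* of their cards.

The expected number of eligible switches has order $n/\log^2n$. By Chebyshev's inequality, there are enough except with probability $O(n^{-1/2})$. If there are not, let $e$ be an independent uniform list of disjoint pairs. We need four facts.

**(A)** Under $\mathbb P^*$, the list $e$ is a uniform list of disjoint pairs, and $\pi$ is uniform and independent of it.

**(B)** $\mathrm{KL}(\pi,e)/n$ is negligible. This follows from Proposition 11 by data processing.

**(C)** Let $g$ be the product of the transpositions $e_i$ over a fixed set of indices. Under $\mathbb P$, the laws of $(\pi g,e)$ and $(\pi,e)$ are within $O(n^{-1/2})$. Indeed, flipping the coins of these switches preserves $e$ and replaces $\pi$ by $\pi g$.

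**(D)** Suppose $\phi(\pi,e)$ has degree at most $n_0/2$ in $\pi$ for each $e$. Then for $x>0$,
$$\mathbb P(|\phi|>x)\le2x^{-2}\,\mathbb E^*\phi^2+O(n^{-20}).$$

To prove (D), note that the last phase is independent of $e$ and of the earlier steps. Applying Proposition 7 to $\phi^2$ bounds the probability, given $e$, by $\min(1,2x^{-2}\mathbb E_\nu\phi(\cdot,e)^2)+n^{-50}$. By Corollary 8, the law of $e$ is within $O(n^{-20})$ of its ideal law.

Now define
$$\epsilon(r,A)=\sup\{\mathbb P(B):\ B\text{ depends only on }(\pi,e_1,\dots,e_r),\ \ \mathbb P^*(B)\le e^{-A}\}.$$
Put $A_1=r_0^2/(n\log^{12}n)$, $r_1=\lfloor r_0/(3\log n)\rfloor$ and $\delta=\log^{-2}n$. By (B),
$$\epsilon(r_0,A_1)\le(\mathrm{KL}(\pi,e)+\log2)/A_1=o(1).\tag{14}$$

**Lemma 12.** If $\log^{10}n\le A\le A_1$ and $r+r_1\le r_0$, then
$$\epsilon(r,A/2)\le\epsilon(r+r_1,A)+2\delta .$$

*Proof.* Let $B$ depend only on $(\pi,e_{\le r})$, with $\mathbb P^*(B)\le e^{-A/2}$. Put $s=\lceil\sqrt{An}\log n\rceil$ and $j=\lfloor r_1/s\rfloor$, so that $j\ge\log^3n$. Divide the $js$ pairs after $e_r$ into $j$ blocks of size $s$.

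Let $\psi_i$ be the average of $1_B(\pi g,e_{\le r})$ over the $2^s$ products $g$ of transpositions from block $i$. Put
$$\bar\psi=\frac1j\sum_i\psi_i,\qquad\phi=\mathbb E^*[\psi_i\mid\pi,e_{\le r}].$$
By (C),
$$\mathbb P(B)=\mathbb E\bar\psi+O(n^{-1/2}).\tag{15}$$

Fix $e_{\le r}$. Then $\phi$ is the convolution of $1_B$ with a conjugation-invariant law on the symmetric group of the $n'=n-2r$ unused points. Decompose $\phi=\phi_{\rm lo}+\phi_{\rm hi}$ under this group, with $\phi_{\rm lo}$ containing the components with $\lambda_1>n'-s$.

A representation with more than $n'-s$ rows has no vector fixed by $s$ disjoint transpositions, by Young's rule. So the convolution annihilates it. If $\lambda_1,\lambda_1'\le n'-s$, then (13) bounds the absolute value of the eigenvalue by
$$\Big(\frac{1+(1-s/n')^{2b_0}}2\Big)^s\le e^{-\Omega(s^2/n)}\le e^{-2A}.$$
Hence
$$\mathbb E^*\phi_{\rm hi}^2\le e^{-4A},\qquad\mathbb E^*\phi_{\rm lo}^2\le\mathbb P^*(B).\tag{16}$$

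The degree of $\phi_{\rm lo}$ is at most $2r+s\le n_0/2$. So (D) gives
$$\mathbb P(|\phi_{\rm lo}|>e^{-A/8})\le2e^{-A/4}+O(n^{-20}).$$

Condition on $(\pi,e_{\le r})$ with $\phi\le2e^{-A/8}$. Under $\mathbb P^*$, the blocks come from disjoint parts of a uniform ordering of the unused points. Lemma 4 bounds the conditional mean of $\exp(\frac A{16}\sum_i\psi_i)$ by $(1+\phi e^{A/8})^{j/2}\le e^j$. So $\bar\psi\ge\delta$ has conditional probability at most $e^{j-A\delta j/16}\le e^{-2A}$.

It follows that the event
$$\{|\phi_{\rm hi}|>e^{-A/8}\}\ \cup\ \{\phi\le2e^{-A/8},\ \bar\psi\ge\delta\}$$
has ideal probability at most $e^{-A}$. Its true probability is therefore at most $\epsilon(r+r_1,A)$. Outside this event and $\{|\phi_{\rm lo}|>e^{-A/8}\}$, we have $\bar\psi<\delta$. Now apply (15). ∎

**Proof of Theorem 2.** Start from (14) and apply Lemma 12 at most $2\log n$ times. This gives some $A\in[\log^{10}n,2\log^{10}n]$ with
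$$\epsilon(r_1,A)=o(1).$$

Let $B\subseteq S_n$ be arbitrary. Repeat the construction in Lemma 12 with this $A$ and with $r=0$. Both (15) and (16) still hold, and now $j\ge n^{1/3}$. Lemma 4 and Hoeffding's lemma give
$$\mathbb P^*(|\bar\psi-\phi|>\delta)\le2e^{-j\delta^2}.$$
Together with (16), this shows that $\mathbb P^*(|\bar\psi-\phi_{\rm lo}|>2\delta)\le e^{-A}$. Hence $\bar\psi-\phi_{\rm lo}\to0$ in $\mathbb P$-probability.

Replace the last phase by the law $\mu'$ of Proposition 7. This changes probabilities by at most $n^{-50}$. Under the modified law, $\phi_{\rm lo}$ has mean $\nu(B)+o(1)$ and second moment at most $2$. Since $0\le\bar\psi\le1$, it follows that $\mathbb E\bar\psi=\nu(B)+o(1)$. By (15),
$$\mu_T(B)=\nu(B)+o(1).$$
All the estimates are uniform in $B$, so $d_n(T)\to0$. ∎

## 7. Proof of Theorem 1

Let $t=\lceil c\log n\rceil$. By the law of large numbers, with probability tending to $1$ the $t$ words lie in a fixed set of size $\exp((ch+o(1))n\log n)$. If $c<1/h$, this size is $o(n!)$, so $d_n(t)\to1$. Together with Theorem 2, this proves (a).

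Since $h\le q\log(e/q)$, we have $1/h>C\log(1/q)\ge K(p)$ for all small enough $q$. For such $p$ the two bounds match, which proves (b).

For (c), the upper bound is $H(\mu_t)\le\min(t(nh+\log2),\log n!)$. The lower bound for $c>1/h$ is Remark 10. For $c\le1/h$, take $t'=\lceil c'\log n\rceil$ with $c'>1/h$. Subadditivity gives
$$H(\mu_t)\ge H(\mu_{t'})-(t'-t)(nh+\log2)=(1-(c'-c)h-o(1))\,n\log n .$$
Let $c'$ decrease to $1/h$. ∎
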